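\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\V}{{\cal V}}
\newcommand{\Z}{{\cal Z}}
\newcommand{\E}{{\cal E}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cqfd}{\mbox{ }\hfill$\Box$\medskip}
\newtheorem{theorem}{THEOREM}
\newtheorem{lemma}{LEMMA}[section]
\newtheorem{prop}{PROPOSITION}
\newtheorem{corol}{COROLLARY}
\newtheorem{remark}{Remark}
\begin{document}

\title{Wave operators and dispersive estimates\\
for the Wave and Schr\"odinger Equations\\
with Rough Potentials of Inverse-Square Size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the wave operators of $-\Delta+V$ are bounded on $L^p(\RR^n)$, $n\geq3$, in an optimal range of exponents, for every real potential with $|V(x)|\leq A|x|^{-2}$ and regular zero energy. The range always contains $[\frac{2n}{n+2},\frac{2n}{n-2}]$. Fixed-time dispersive estimates for the Schr\"odinger and wave equations follow.
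\end{abstract}

\section{Introduction}

Let $V$ be a real measurable function on $\RR^n$, $n\geq 3$, and let $P_V=-\Delta+V$. We study the Cauchy problems
\begin{eqnarray}
i\partial_t u-P_Vu=0, &\qquad& u(0)=f,\label{eq:S}\\
\partial_t^2u+P_Vu=0, &\qquad& u(0)=f,\ \ \partial_tu(0)=g,\label{eq:W}
\end{eqnarray}
under the two scale-invariant assumptions
\begin{equation}\label{hyp}
|V(x)|\leq \frac{A}{|x|^2},\qquad
\|u\|_{\dot H^1}\leq A\|P_Vu\|_{\dot H^{-1}}\quad(u\in\dot H^1).
\end{equation}
The second says that zero energy is regular, that is, $P_V:\dot H^1\to\dot H^{-1}$ is invertible. It holds if $P_V\geq -c\Delta$ for some $c>0$. This covers subcritical point dipoles and, by Hardy's inequality, the case $V\geq a|x|^{-2}$ with $a>-(n-2)^2/4$. Bound states are also allowed. For $V\in L^{n/2}$ the condition means that zero is neither an eigenvalue nor a resonance.

Burq, Planchon, Stalker and Tahvildar-Zadeh \cite{BPST} proved Strichartz estimates for (\ref{eq:S}) and (\ref{eq:W}) when $V=a|x|^{-2}$. They proposed this potential as a model for problems where the scaling is critical but not exact. Since the $L^1$--$L^\infty$ estimate can fail, they asked \cite[Remark 2]{BPST} whether the dispersive estimate
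\begin{equation}\label{disp}
\|u(t)\|_{L^p}\leq C|t|^{-n(\frac12-\frac1p)}\|f\|_{L^{p'}}
\end{equation}
for (\ref{eq:S}) survives for $p$ near $2n/(n-2)$.

The Strichartz estimates have since been extended to wider classes of critical potentials \cite{BPST2,BM}. These proofs use Kato smoothing, as in \cite{RodS}, and give bounds integrated in time. To our knowledge, the fixed-time results for potentials of inverse-square size rely on homogeneity or symmetry (see \cite{FFFP,FSWZZ,WXZZ} and references therein). In particular, Miao, Su and Zheng \cite{MSZ} answered the question for $V=a|x|^{-2}$, using separation of variables to bound intertwining operators on $L^p$.

For potentials without symmetry, the strongest available tool is Yajima's theorem \cite{Yaj} that the wave operators
\[
W_\pm=\mathop{\mbox{s-lim}}_{t\to\pm\infty}\ e^{itP_V}e^{it\Delta}
\]
are bounded on $L^p$. It transfers estimates from functions of $-\Delta$ to functions of $P_V$. The theorem and its three-dimensional refinements \cite{Bec,BS} need either faster decay or a summability condition that excludes $|x|^{-2}$. So does the dispersive estimate of \cite{BG}. For $n\geq4$ some smoothness is needed as well. Goldberg and Visan \cite{GV} showed that (\ref{disp}) can fail at $p=\infty$ for continuous compactly supported $V$. Erdo\u{g}an, Goldberg and Green \cite{EGG} showed that for such $V$ the wave operators can be unbounded when $p>2n/(n-3)$.

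In this work we bound the wave operators under (\ref{hyp}) alone. We assume no smallness, sign, symmetry or smoothness. Let $p_V$ be the supremum of the exponents $\frac{2n}{n-2}\leq p<\infty$ for which $P_V$ obeys the Sobolev inequality
\begin{equation}\label{HLS}
\|P_V^{-1}F\|_{L^p}\leq C\|F\|_{L^b},\qquad \frac1b=\frac1p+\frac2n,\qquad F\in C_0^\infty .
\end{equation}
Our main result, Theorem~\ref{thm:main}, is that $W_\pm$ and $W_\pm^*$ are bounded on $L^p$ for
\begin{equation}\label{range}
p_*'<p<p_*,\qquad p_*:=\min\Big\{p_V,\ \frac{2(n-1)}{n-3}\Big\},
\end{equation}
and that $p_*>2n/(n-2)$. The question of \cite{BPST} therefore has a positive answer, on the positive spectral subspace, for the whole class (\ref{hyp}).

Neither number in (\ref{range}) can be increased. The first is an obstruction for each potential with $P_V\geq-c\Delta$. When $n=3$ the second is infinite, so for each such potential we find the range of exponents exactly, apart from its endpoints. When $n\geq4$ the second is the exact threshold already for generic continuous compactly supported potentials (Theorem~\ref{thm:sharp}). It is smaller than the exponent found in \cite{EGG}. The same proof gives the optimal range, away from zero energy, for arbitrary short-range potentials (Theorem~\ref{thm:short}).

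\begin{remark}\rm
If $V\geq0$ then $p_V=\infty$, because the kernel of $P_V^{-1}$ lies between $0$ and that of $(-\Delta)^{-1}$. Also $p_V=\infty$ if $V\in L^{n/2}$, because $(-\Delta)^{-1}V$ is then compact on $L^p$, $\frac n{n-2}<p<\infty$, with spectrum independent of $p$. For $V=a|x|^{-2}$ with $a<0$ one has $p_V=n/(\lambda-\sqrt{\lambda^2+a})$, where $\lambda=\frac{n-2}2$ (see \cite{KMVZZ}). This tends to $\frac{2n}{n-2}$ as $a\downarrow-\lambda^2$. Thus $[\frac{2n}{n+2},\frac{2n}{n-2}]$ is the largest range valid for all potentials satisfying (\ref{hyp}).
\end{remark}

The idea of the proof is to fix the frequency and add the potential one dyadic shell at a time. Let $s=|\frac12-\frac1p|$. The shell $|x|\sim\rho$ changes the wave operator by about $\rho^{-1}$ on $L^2$, and a soft argument turns this into $\rho^{-1+ns}$ on $L^p$. That falls just short of $p=\frac{2n}{n-2}$. For the first Born term, a formula of Yajima gives the better bound $\rho^{-1+(n-1)s}$. We show that, up to a quadratic error, the effect of the shell factors into this Born term and the wave and scattering operators of the potential inside the shell. The result is a quadratic recursion for the norms, which we solve by a continuity argument in $p$.

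There are three further sections. Section~2 contains weighted-$L^2$ bounds for the resolvent, uniform over a class of potentials. In Section~3 we carry out the recursion. In Section~4 we sum over frequencies, deduce the estimates for (\ref{eq:S}) and (\ref{eq:W}), and prove optimality.

\subsection{Notations}

We write $D=-i\nabla$, $P_0=-\Delta$, $B_\rho=\{|x|<\rho\}$ and $\la x\ra=(1+|x|^2)^{1/2}$. For $1<p<\infty$ we set
\[
s(p):=\Big|\frac12-\frac1p\Big| .
\]
Inner products are linear in the first entry. An estimate with $\eps$ in an exponent holds for every $\eps>0$. The letter $\beta$ denotes a function in $C_0^\infty(0,\infty)$, and $\tilde\beta$ is another one, equal to $1$ near ${\rm supp}\,\beta$. The letter $\Phi$ denotes a Fourier multiplier with symbol in $C_0^\infty(\RR^n)$.

To treat all frequencies at once we use square functions. Let $U_jf(x)=f(2^jx)$. For a sequence $X=(X_j)_{j\in\ZZ}$ of bounded operators on $L^2$, let $N_p(X)$ be the best constant in
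\[
\Big\|\Big(\sum_j|U_jX_jU_j^{-1}f_j|^2\Big)^{1/2}\Big\|_{L^p}\leq N_p(X)\Big\|\Big(\sum_j|f_j|^2\Big)^{1/2}\Big\|_{L^p},
\]
for finite sequences $f_j\in L^2\cap L^p$. A single operator is regarded as a constant sequence. The quantity $N_p$ is subadditive, submultiplicative, and lower semicontinuous under strong $L^2$ limits. By interpolation, $\log N_p$ is convex in $1/p$. Moreover
\[
N_2(X)=\sup_j\|X_j\|_{L^2\to L^2},\qquad N_p(X^*)=N_{p'}(X).
\]
By the Fefferman--Stein inequality, $N_p(X)\lesssim1$ when the $X_j$ are uniformly dominated by the Hardy--Littlewood maximal function. This applies to $\Phi$ and, uniformly, to its dilates.

\section{Weighted-$L^2$ estimates for the resolvent}

\subsection{A uniform limiting absorption principle}

Fix $A>0$ and $0<\sigma,\delta\leq1$. Let $\V$ be the set of real potentials such that
\begin{equation}\label{class}
\begin{array}{l}
|V(x)|\leq A(|x|^{-2}+|x|^{-1-\sigma}),\\[1mm]
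\|u\|_{\dot H^1}\leq A\|P_Vu\|_{\dot H^{-1}}\quad\mbox{for all $u\in H^1$ supported in $B_\delta$.}
\end{array}
\end{equation}
The case (\ref{hyp}) corresponds to $\sigma=1$. All constants in this section and the next are uniform over $V\in\V$.

By Hardy's inequality, $P_V$ is bounded from $H^1$ to $\dot H^{-1}$. Fix $\chi\in C_0^\infty(B_\delta)$ equal to $1$ near the origin. The norms of $H^{-1}$ and $\dot H^{-1}$ are equivalent on distributions supported in $B_\delta$, and $[\Delta,\chi]$ maps $L^2(B_\delta)$ to $H^{-1}$. Hence
\begin{equation}\label{local}
\|\chi u\|_{H^1}\lesssim\|\chi P_Vu\|_{H^{-1}}+\|u\|_{L^2(B_\delta)},\qquad u\in H^1_{\rm loc}.
\end{equation}
Since $V$ is bounded on the support of $1-\chi$, it follows that $\|u\|_{H^1}\lesssim\|P_Vu\|_{H^{-1}}+\|u\|_{L^2}$ for $u\in H^1$. We also have
\[
|{\rm Im}\,z|\,\|u\|_{L^2}^2\leq\|(P_V-z)u\|_{H^{-1}}\|u\|_{H^1}.
\]
So for $z\notin\RR$ the map $P_V-z:H^1\to H^{-1}$ and its adjoint are bounded below, and
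\begin{equation}\label{res}
\|(P_V-z)^{-1}\|_{H^{-1}\to H^1}\leq C_z .
\end{equation}
In particular $P_V$ is self-adjoint on $\{u\in H^1:P_Vu\in L^2\}$. We always use this realization.

For $k>0$ let $R^\pm(k)=(P_0-k^2\mp i0)^{-1}$, and set
\[
\E_ka(x)=\int_{S^{n-1}}e^{ikx\cdot\omega}a(\omega)\,d\omega,\qquad
E(k)=\frac{R^+(k)-R^-(k)}{2\pi i}=c_nk^{n-2}\E_k\E_k^* .
\]
Thus $\beta(|D|)=\int\beta(k)E(k)\,dk^2$, where $dk^2=2k\,dk$. We use the weight $w(x)=|x|^{-1}+|x|^{-\frac12-\frac\sigma{10}}$ and the norms
\[
\|u\|_Y=\|wu\|_{L^2},\qquad\|F\|_{Y^*}=\|F/w\|_{L^2},\qquad
\|u\|_*=\sup_{\rho\geq1}\rho^{-1/2}\|u\|_{L^2(B_\rho)} .
\]
Then $H^1\subset Y$ and $Y^*\subset H^{-1}$. For $\rho\geq1$,
\begin{equation}\label{tail}
\|V\|_{Y\to Y^*}\lesssim1,\qquad\|V\one_{|x|\geq\rho}\|_{Y\to Y^*}\lesssim\rho^{-4\sigma/5}.
\end{equation}
We recall the classical estimates for the free resolvent \cite{Ag,AH,Yaf}. They hold uniformly for $k$ in a compact set $J\subset(0,\infty)$.
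\begin{itemize}
\item[(i)] As an operator $Y^*\to Y$, $(P_0-z)^{-1}$ is norm continuous up to $(0,\infty)$ from either side. The limits $R^\pm(k)$ map $Y^*$ boundedly into $H^1_{\rm loc}$, and $\|R^\pm(k)F\|_*\lesssim\|F\|_{Y^*}$.
\item[(ii)] $\|\E_ka\|_Y+\|\E_ka\|_*\lesssim\|a\|_{L^2}$.
\item[(iii)] For $\rho\geq1$,
\[
\int_J\big(\|R^\pm(k)f\|_Y^2+\rho^{-1}\|R^\pm(k)f\|_{L^2(B_\rho)}^2\big)\,dk\lesssim\|f\|_{L^2}^2 .
\]
\end{itemize}
The singularity of $w$ at the origin is harmless here. If the symbol of $\Phi$ equals $1$ near the spheres $|\xi|\in J$, then $\Phi R^\pm$ is smoothing and $(1-\Phi)R^\pm$ maps $H^{-1}$ to $H^1$.

\begin{theorem}\label{thm:lap}
For $V\in\V$ and $k\in J$ the operators $1+R^\pm(k)V$ are invertible on $Y$, with uniformly bounded inverses.
\end{theorem}

{\em Proof}: We follow Agmon \cite{Ag}, but let the potential vary. We first prove a uniform lower bound. If there is none, we can find $V_j\in\V$, $k_j\to k$ and $u_j$ with
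\[
\|u_j\|_Y=1,\qquad f_j:=u_j+R^\pm(k_j)V_ju_j\to0\ \mbox{ in }Y.
\]
By (i), $v_j:=u_j-f_j$ is bounded in $Y$, in $H^1_{\rm loc}$ and for $\|\cdot\|_*$. Along a subsequence, $v_j\to v$ in $L^2_{\rm loc}$ and $V_j\to V$ weak-$*$ in $L^\infty_{\rm loc}(\RR^n\setminus0)$. The limit $V$ is real and obeys the pointwise bound in (\ref{class}). The sequence $V_ju_j$ converges weakly to $Vv$ in $Y^*$, so $v=-R^\pm(k)Vv$.

Pairing with $Vv$ and taking imaginary parts gives $\E_k^*(Vv)=0$. Agmon's division theorem \cite[Theorem 3.2]{Ag} states that $\la x\ra^{\tau-1}R^\pm(k)F\in L^2$ if $\la x\ra^\tau F\in L^2$, $\tau>\frac12$, and $\E_k^*F=0$. We apply it to $F=\Phi(Vv)$, with $\Phi$ as above, and note that $(1-\Phi)R^\pm$ preserves polynomial decay. Each application improves the decay of $v$ by $\la x\ra^{-\sigma}$, so $v\in L^2$.

By Kato's theorem, an $L^2$ solution of $P_Vv=k^2v$ with $V=o(|x|^{-1})$ vanishes for large $|x|$ \cite[\S XIII.13]{RS}. Unique continuation in $\RR^n\setminus0$, where $V$ is locally bounded, gives $v=0$.

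Now $P_{V_j}v_j=k_j^2v_j-V_jf_j$, so (\ref{local}) shows that $\chi v_j\to0$ in $H^1$. The bound on $\|v_j\|_*$ makes the tails of $v_j$ uniformly small in $Y$. Hence $v_j\to0$ in $Y$, a contradiction.

It remains to show that the adjoint $1+VR^\mp$ is injective on $Y^*$. If $F=-VR^\mp F$, then $u=R^\mp F$ solves $u+R^\mp Vu=0$. So $u=0$ and $F=0$. \cqfd

We can now define
\[
T(k):=V(1+R^+(k)V)^{-1}:Y\to Y^* .
\]
If $Z(k):Y\to Y^*$ is continuous and compactly supported in $k>0$, we set
\[
I_\pm(Z)=\int R^\pm(k)Z(k)E(k)\,dk^2,\qquad
I_0(Z)=\int E(k)Z(k)E(k)\,dk^2=\frac{I_+(Z)-I_-(Z)}{2\pi i}.
\]
By (iii) these integrals converge weakly, and
\begin{equation}\label{L2}
\|I_\pm(Z)\|_{L^2\to L^2}\lesssim\sup_k\|Z(k)\|_{Y\to Y^*}.
\end{equation}
In the spectral representation of $P_0$, the operator $I_0(Z)$ acts on each sphere $|\xi|=k$ separately. That is, $E(k)I_0(Z)f=E(k)Z(k)E(k)f$ for almost every $k$. Therefore, for $m\in C_0^\infty(\RR^n)$ and $\bullet\in\{+,-,0\}$,
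\begin{equation}\label{mult}
I_\bullet\big(Z_1\,m(D)E\,Z_2\big)=I_\bullet(Z_1)\,m(D)\,I_0(Z_2).
\end{equation}

Theorem~\ref{thm:lap} and (i) show that $w(P_V-z)^{-1}w$ is continuous up to $(0,\infty)$. The theory of locally smooth perturbations \cite[Chapters 4, 5]{Yaf} then gives the following facts. The operators $W_\pm$ exist and are isometries onto the range of $\Pi:=\one_{(0,\infty)}(P_V)$. They intertwine $P_0$ and $P_V$, and
\begin{equation}\label{stat}
W_-\beta(|D|)=\beta(|D|)-I_+(\beta T).
\end{equation}
Since $W_+f=\overline{W_-\bar f}$, it suffices to study $W:=W_-$.

\subsection{Truncated potentials}

For $\rho\geq1$ the potential $V\one_{B_\rho}$ again belongs to $\V$. Let $T_\rho(k)$ be the corresponding operator $T(k)$. We write $Z\in\Z(\rho,\eta)$ if
\[
Z=\one_{B_\rho}Z\one_{B_\rho},\qquad\|\partial_k^lZ(k)\|_{Y\to Y^*}\leq C_l\,\eta\,\rho^l\quad(l\geq0).
\]
Here the $C_l$ are locally uniform in $k$ and independent of $\rho$, $\eta$ and $V$.

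\begin{lemma}\label{lem:trunc}
If $Z_i\in\Z(\rho,\eta_i)$, then $Z_1R^+Z_2\in\Z(\rho,\eta_1\eta_2)$. For $1\leq r\leq\rho$ we have
\[
T_\rho\in\Z(\rho,1),\qquad T_\rho-T_r\in\Z(\rho,r^{-4\sigma/5}).
\]
Finally, $T_\rho\to T$ in norm as $\rho\to\infty$, locally uniformly in $k$.
\end{lemma}

{\em Proof}: The function $\one_{B_\rho}R^+(k)\one_{B_\rho}$ continues analytically across $(0,\infty)$. For ${\rm Im}\,k<0$ it equals $\one_{B_\rho}[(P_0-k^2)^{-1}+2\pi iE(k)]\one_{B_\rho}$. Expand $e^{\pm({\rm Im}\,k)x\cdot\omega}$ in a power series, and write $(x\cdot\omega)^l$ as a sum of $n^l$ monomials. By (ii), $\one_{B_\rho}E(k)\one_{B_\rho}:Y^*\to Y$ is then uniformly bounded for $|{\rm Im}\,k|\leq1/\rho$. Cauchy's estimates give
\[
\|\one_{B_\rho}\partial_k^lR^+(k)\one_{B_\rho}\|_{Y^*\to Y}\lesssim\rho^l ,
\]
which proves the first claim. The claim on $T_\rho$ follows by induction from $\partial_kT_\rho=-T_\rho(\partial_kR^+)T_\rho$. The others follow from (\ref{tail}) and the resolvent identity
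\begin{equation}\label{diff}
T_\rho-T_r=(1-T_\rho R^+)\,V\one_{B_\rho\setminus B_r}\,(1-R^+T_r),
\end{equation}
which also holds for $\rho=\infty$. \cqfd

\section{Frequency-localized $L^p$ estimates}

In this section $(V_j)_{j\in\ZZ}$ is an arbitrary sequence in $\V$. Every object built from the potential is thus a sequence, and we suppress the index $j$.

\begin{theorem}\label{thm:loc}
If $s(p)<\frac\sigma{n-1}$, then $N_p(\Phi I_\pm(\beta T))<\infty$ for all $\beta$ and $\Phi$. In particular $N_p(\Phi W\beta(|D|))<\infty$.
\end{theorem}

\subsection{Estimates at a single spatial scale}

Let $\iota_{\tau,\omega}x=x-2(x\cdot\omega-\tau)\omega$ be the reflection in the hyperplane $x\cdot\omega=\tau$. For $r>0$ we consider the averages over shells and over reflections,
\begin{eqnarray*}
{\cal S}_rh(x)&=&\frac1{r(|x|+r)^{n-1}}\int_{||y|-|x||\leq r}h(y)\,dy,\\
{\cal R}_rh(x)&=&\int_{S^{n-1}}\int_\RR h(\iota_{\tau,\omega}x)\,\frac{d\tau\,d\omega}{r\la\tau/r\ra^2}.
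\end{eqnarray*}

\begin{lemma}\label{lem:max}
Let ${\cal A}$ be ${\cal S}_r$ or ${\cal R}_r$. Suppose that $|X_jf|^2+|X_j^*f|^2\leq M^2{\cal A}(|f|^2)$ for all $j$ and $f$. Then $N_p(X)\leq C_pM$ for $1<p<\infty$, with $C_p$ independent of $r$.
\end{lemma}

{\em Proof}: The operator ${\cal R}_r$ is symmetric, and the kernel of ${\cal S}_r$ is comparable to its transpose. Conjugation by $U_j$ only changes $r$. Let ${\cal M}h$ be the supremum over $r$ of the averages of $|h|$.

We claim that ${\cal M}$ is bounded on $L^q$ for $1<q<\infty$. For shells, ${\cal M}h$ is dominated by the maximal function of the spherical mean of $|h|$, taken on the half-line with the doubling measure $t^{n-1}dt$. For reflections, ${\cal M}h(x)\lesssim\int(M_\omega h)(\iota_{0,\omega}x)\,d\omega$, where $M_\omega$ is the one-dimensional maximal operator in the direction $\omega$. This proves the claim.

For $h\geq0$ we now have
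\[
\int\sum_j|U_jX_jU_j^{-1}f_j|^2\,h\lesssim M^2\int\sum_j|f_j|^2\,{\cal M}h .
\]
Taking $q=(p/2)'$ proves the lemma for $p>2$. The same argument applies to $X^*$, and the other exponents follow by duality and interpolation. \cqfd

The next lemma converts weighted-$L^2$ bounds into $L^p$ bounds, with a loss.

\begin{lemma}\label{lem:crude}
If $Z\in\Z(\rho,\eta)$, then $N_p(\Phi I_\pm(\beta Z))\lesssim\eta\,\rho^{\,ns(p)+\eps}$ for $1<p<\infty$.
\end{lemma}

{\em Proof}: We may assume that the symbol of $\Phi$ is $1$ near the spheres $|\xi|\in{\rm supp}\,\beta$. By the asymptotics of Hankel functions, the convolution kernel of $\Phi R^\pm(k)$ has the form
\[
e^{\pm ik|x|}b_\pm(k,x),\qquad|\partial_k^lb_\pm(k,x)|\lesssim\la x\ra^{-\frac{n-1}2}.
\]
The kernel of $E(k)=\Phi E(k)$ is a linear combination of these two. Put $\mu(x)=(1+|x|/\rho)^{-\frac{n-1}2}$. Then
\[
\|\one_{B_\rho}\la x-\cdot\ra^{-\frac{n-1}2}\|_Y\lesssim\mu(x).
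\]
For $|x|\leq2\rho$ this follows by rearrangement. For $|x|\geq2\rho$ it follows from $\|w\|_{L^2(B_\rho)}\lesssim\rho^{(n-1)/2}$. Since $||x-z|-|x||\leq\rho$ for $z\in B_\rho$, we can write
\begin{equation}\label{rows}
\one_{B_\rho}(z)\,(\Phi R^\pm(k))(x,z)=e^{\pm ik|x|}c^\pm_x(k,z),\qquad
\|\partial_k^lc^\pm_x(k,\cdot)\|_Y\lesssim\rho^l\mu(x).
\end{equation}
The same holds for the transposed kernel.

Let $X=\Phi I_\pm(\beta Z)$, with kernel $X(x,y)$. Using (\ref{rows}) on one side of $Z$ and (iii) on the other, we get
\begin{equation}\label{rowL2}
\|X(x,\cdot)\|_{L^2}+\|X(\cdot,x)\|_{L^2}\lesssim\eta\,\mu(x).
\end{equation}
Using (\ref{rows}) on both sides gives integrals in $k$ with phases $k(\pm|x|\pm|y|)$. Integration by parts yields, for every $l$,
\begin{equation}\label{ptw}
|X(x,y)|\lesssim\eta\,\mu(x)\mu(y)\Big(1+\frac{||x|-|y||}\rho\Big)^{-l}.
\end{equation}

Let $r_i=2^i\rho^{1+\eps}$. Split $X=\sum_{i\geq0}X^{(i)}$ by restricting the kernel to $||x|-|y||\leq r_0$ when $i=0$, and to $r_{i-1}<||x|-|y||\leq r_i$ when $i\geq1$. On the support of the kernel of $X^{(i)}$,
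\[
\mu(x)^2+\mu(y)^2\lesssim\frac{r_i^{n-1}}{(|x|+r_i)^{n-1}} .
\]
By (\ref{rowL2}) and Cauchy--Schwarz, $|X^{(0)}f|^2\lesssim\eta^2r_0^n\,{\cal S}_{r_0}(|f|^2)$. For $i\geq1$, (\ref{ptw}) with $l$ large depending on $\eps$ gives
\[
|X^{(i)}f|\lesssim\eta\,(\rho/r_i)^lr_i^n\,{\cal S}_{r_i}|f|\lesssim\eta\,2^{-i}\big({\cal S}_{r_i}(|f|^2)\big)^{1/2}.
\]
The adjoints obey the same bounds. By Lemma~\ref{lem:max}, $N_q(X)\lesssim\eta\,r_0^{n/2}$ for all $1<q<\infty$. We take $q$ close to $1$ or $\infty$ and interpolate with (\ref{L2}). \cqfd

When $Z$ is a multiplication operator, $n$ can be replaced by $n-1$.

\begin{lemma}\label{lem:born}
Let $Q$ be a sequence of functions supported in $B_{2\rho}$, $\rho\geq1$, with $|Q|\lesssim\rho^{-1-\sigma}$. Then $N_p(\Phi I_\pm(\beta Q))\lesssim\rho^{-\sigma+(n-1)s(p)+\eps}$ for $1<p<\infty$.
\end{lemma}

{\em Proof}: By (iii), $N_2(\Phi I_\pm(\beta Q))\lesssim\rho^{-\sigma}$. By interpolation, it suffices to bound $N_q$ by $C\rho^{\frac{n-1}2-\sigma}$ for all $1<q<\infty$.

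Both the input and the output have bounded frequencies. We may therefore replace $Q$ by $\tilde Q=\Phi_1Q$, where $\Phi_1$ has a compactly supported symbol equal to $1$ on a large fixed ball. Let $f$ be a Schwartz function and $f_1=\beta(|D|)f$. Following Yajima \cite{Yaj}, we write
\begin{eqnarray*}
I_\pm(\beta\tilde Q)f(x)&=&(2\pi)^{-2n}\iint e^{ix\cdot(\xi+\zeta)}
\frac{\widehat{\tilde Q}(\zeta)\hat f_1(\xi)}{|\zeta|^2+2\xi\cdot\zeta\mp i0}\,d\zeta\,d\xi\\
&=&\pm i(2\pi)^{-n}\int_{S^{n-1}}\int_0^\infty K(x\cdot\omega\mp t,\omega)f_1(x\mp2t\omega)\,dt\,d\omega,
\end{eqnarray*}
where
\[
K(\tau,\omega)=\int_0^\infty e^{ir\tau}\,\widehat{\tilde Q}(r\omega)\,r^{n-2}\,dr .
\]
Here we put $\zeta=r\omega$ and used $(y\mp i0)^{-1}=\pm i\int_0^\infty e^{\mp ity}dt$. With $\tau=x\cdot\omega\mp t$ we have $x\mp2t\omega=\iota_{\tau,\omega}x$. Reflections are measure-preserving involutions. So the operator acting on $f_1$ and its adjoint are both dominated by
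\[
h\mapsto\iint|K(\tau,\omega)|\,|h(\iota_{\tau,\omega}x)|\,d\tau\,d\omega
\leq\rho^{1/2}\|\la\tau/\rho\ra K\|_{L^2}\big({\cal R}_\rho(|h|^2)(x)\big)^{1/2}.
\]
Since $n\geq3$, the factor $r^{n-2}$ vanishes at $r=0$, and $|\zeta|^{n-3}$ is bounded on the support of $\widehat{\tilde Q}$. Plancherel's theorem in $r$ and Hardy's inequality in $\zeta$ give
\[
\|\la\tau/\rho\ra K\|_{L^2}\lesssim\|\widehat{\tilde Q}\|_{L^2}+\rho^{-1}\|\nabla\widehat{\tilde Q}\|_{L^2}\lesssim\|Q\|_{L^2}\lesssim\rho^{\frac n2-1-\sigma}.
\]
Lemma~\ref{lem:max} completes the proof. \cqfd

\subsection{Adding one shell}

Between separated regions, the outgoing resolvent can be replaced by a piece of the spectral measure. This is an elementary case of the microlocal resolvent estimates of Isozaki and Kitada \cite{IK}. It will allow us to use (\ref{mult}).

\begin{lemma}\label{lem:out}
Let $e$ be a unit vector and let $J\subset(0,\infty)$ be compact. There is $m\in C_0^\infty(\RR^n)$ such that the convolution kernel of $R^+(k)-2\pi i\,m(D)E(k)$ and all its $k$-derivatives are $O(|y|^{-\infty})$ in the region $y\cdot e\geq|y|/2\geq1$, uniformly for $k\in J$.
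\end{lemma}

{\em Proof}: Let $\psi\in C_0^\infty(\RR^n\setminus0)$ equal $1$ near $\{|\xi|\in J\}$. Let $m_0$ be smooth and homogeneous of degree zero on $\RR^n\setminus 0$, with $m_0=1$ for $\xi\cdot e\geq|\xi|/4$ and $m_0=0$ for $\xi\cdot e\leq-|\xi|/4$. With $m=\psi m_0$, the operator in question is
\[
(1-\psi)R^++\psi(1-m_0)R^++\psi m_0R^- .
\]
The first term has a smooth symbol of order $-2$, so its kernel decays rapidly. For the others we use $R^\pm(k)=\pm i\int_0^\infty e^{\mp it(P_0-k^2)}dt$. The resulting phases $y\cdot\xi\mp t|\xi|^2$ have $\xi$-gradients $y\mp2t\xi$. On the respective supports $\pm\xi\cdot e\leq|\xi|/4$, so $|y\mp2t\xi|\gtrsim|y|+t$. Integration by parts in $\xi$ proves the claim. \cqfd

{\em Proof of Theorem~\ref{thm:loc}}: For $0\leq s<\frac12$, let $\gamma(s)$ be the infimum of the numbers $\gamma\geq0$ with the following property. For all $\beta$ and $\Phi$, both signs, and both $p$ with $s(p)=s$, there is a constant $C$ such that
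\[
N_p(\Phi I_\pm(\beta T_\rho))\leq C\rho^\gamma,\qquad\rho=1,2,4,\dots
\]
Lemmas~\ref{lem:trunc} and \ref{lem:crude} give $0\leq\gamma(s)\leq ns$. By interpolation $\gamma$ is convex. Hence $\gamma$ is continuous on $[0,\frac12)$ and $\gamma(0)=0$.

Let $s=s(p)<\frac\sigma{n-1}$ and let $\rho\geq4$ be dyadic. Set
\[
Q=V\one_{B_{2\rho}\setminus B_\rho},\qquad T'=T_{\rho/4}.
\]
The operators $Q$, $T_{2\rho}-T'$ and $T_\rho-T'$ all belong to $\Z(2\rho,\rho^{-4\sigma/5})$. So (\ref{diff}) and Lemma~\ref{lem:trunc} give
\begin{equation}\label{first}
T_{2\rho}-T_\rho=(1-T'R^+)\,Q\,(1-R^+T')\quad\mbox{modulo }\Z(2\rho,\rho^{-8\sigma/5}).
\end{equation}

Split $Q=\sum_eQ_e$ into a fixed finite number of pieces, with $Q_e$ supported in the cone $x\cdot e\geq\frac9{10}|x|$. If $x\in{\rm supp}\,Q_e$ and $|z|\leq\rho/4$, then $y=x-z$ satisfies $|y|\geq3\rho/4$ and $y\cdot e\geq|y|/2$. Let $m$ be given by Lemma~\ref{lem:out} with $J={\rm supp}\,\tilde\beta$, and put
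\[
M_e=2\pi i\,m(D),\qquad M_e'=2\pi i\,m(-D).
\]
For $k\in J$ we may then replace $Q_eR^+T'$ by $Q_eM_eET'$. Since the kernels of $R^+$ and $E$ are even, we may also replace $T'R^+Q_e$ by $T'M_e'EQ_e$. The errors lie in $\Z(2\rho,\rho^{-l})$ for every $l$. Thus
\[
\beta(T_{2\rho}-T_\rho)=\sum_e(1-\tilde\beta T'M_e'E)\,\beta Q_e\,(1-M_eE\tilde\beta T')+\beta Z,
\]
with $Z\in\Z(2\rho,\rho^{-8\sigma/5})$. We apply $I_\pm$ and use (\ref{mult}). This gives the factorization
\begin{eqnarray}\label{factor}
\lefteqn{I_\pm(\beta T_{2\rho})-I_\pm(\beta T_\rho)\ =\ I_\pm(\beta Z)}\\
&&{}+\sum_e\Big(I_\pm(\beta Q_e)-I_\pm(\tilde\beta T')M_e'I_0(\beta Q_e)\Big)\Big(1-M_eI_0(\tilde\beta T')\Big).\nonumber
\end{eqnarray}

Multiply (\ref{factor}) on the left by $\Phi$. Every factor $I_\bullet$ is now preceded by a multiplier with symbol in $C_0^\infty$, independent of $\rho$ and $j$. We estimate the factors containing $Q_e$ by Lemma~\ref{lem:born}, and those containing $T'$ by the definition of $\gamma$. For the term containing $Z$ we use Lemma~\ref{lem:crude}, noting that
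\[
ns<\frac{n\sigma}{n-1}\leq\frac{3\sigma}2=\frac{8\sigma}5-\frac\sigma{10}.
\]
We obtain
\begin{equation}\label{rec}
N_p\big(\Phi I_\pm(\beta T_{2\rho})-\Phi I_\pm(\beta T_\rho)\big)\lesssim\rho^{\,2\gamma(s)-\sigma+(n-1)s+\eps}+\rho^{-\sigma/10}.
\end{equation}
Summing over dyadic $\rho$ gives $\gamma(s)\leq\max\{0,\,2\gamma(s)-\sigma+(n-1)s\}$. So for each $s\in[0,\frac\sigma{n-1})$,
\[
\mbox{either}\quad\gamma(s)=0\quad\mbox{or}\quad\gamma(s)\geq\sigma-(n-1)s>0 .
\]
These conditions define disjoint relatively closed subsets of the interval, and the first contains $0$. Hence $\gamma$ vanishes on the whole interval.

The right side of (\ref{rec}) is therefore summable over dyadic $\rho$, and $N_p(\Phi I_\pm(\beta T_\rho))$ is bounded. By Lemma~\ref{lem:trunc} and (\ref{L2}), $I_\pm(\beta T_\rho)\to I_\pm(\beta T)$ in norm on $L^2$. This proves the first assertion, and the second follows from (\ref{stat}). \cqfd

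\section{Wave operators and dispersive estimates}

\subsection{Boundedness of the wave operators}

\begin{theorem}\label{thm:main}
Let $n\geq3$, let $V$ satisfy {\rm(\ref{hyp})}, and let $p_*=\min\{p_V,\frac{2(n-1)}{n-3}\}$. Then $p_*>\frac{2n}{n-2}$, and $W_\pm$ and $W_\pm^*$ are bounded on $L^p(\RR^n)$ for $p_*'<p<p_*$.

Conversely, suppose that $P_V\geq-c\Delta$ with $c>0$, and that $W_\pm$ and $W_\pm^*$ are bounded on $L^p$ for some $2<p<\infty$. Then $p\leq p_V$.
\end{theorem}

\begin{theorem}\label{thm:short}
Let $n\geq3$, $0<\sigma\leq1$, and let $V$ be real with $|V(x)|\leq C\la x\ra^{-1-\sigma}$. Let $\theta\in C^\infty(\RR)$ vanish near $0$ and equal $1$ near $+\infty$. Then $W_\pm\theta(P_0)$ is bounded on $L^p(\RR^n)$ whenever $s(p)<\frac\sigma{n-1}$.
\end{theorem}

Fix $\beta$ with $\sum_j\beta(2^{-j}k)=1$ for $k>0$. Set
\[
\Delta_j=\beta(2^{-j}|D|),\qquad V_j(x)=4^{-j}V(2^{-j}x).
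\]
Both theorems rest on the following proposition. Its last step uses the almost orthogonality of the frequency localizations for $P_0$ and $P_V$, in the spirit of \cite[\S4]{BPST}.

\begin{prop}\label{prop:sum}
Suppose that $V_j\in\V$ for all $j$ in a set ${\cal J}\subset\ZZ$, and let $0<s_0\leq\frac\sigma{n-1}$. Suppose that for some $z\notin\RR$ the sequence $G=((P_{V_j}-z)^{-1})_{j\in{\cal J}}$ satisfies $N_p(G)<\infty$ whenever $s(p)<s_0$. Then $\sum_{j\in{\cal J}}W\Delta_j$ is bounded on $L^p$ whenever $s(p)<s_0$.
\end{prop}

{\em Proof}: Let $W_j$ be the wave operator of $V_j$, and let $X_j=W_j\Delta_0$. By scaling, $W\Delta_j=U_jX_jU_j^{-1}$. We first remove the cutoff $\Phi$ from Theorem~\ref{thm:loc}.

With $M=(P_0-z)\tilde\beta(|D|)$, the intertwining property gives $X=GXM$. Let $\Phi_L=\varphi(D/L)$, where $\varphi\in C_0^\infty$ equals $1$ near $0$. Then
\begin{equation}\label{iter}
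X=G\Phi_LXM+G(1-\Phi_L)XM .
\end{equation}
By (\ref{res}), $N_2(G(1-\Phi_L))\lesssim1/L$. For $s(q)<s_0$, $N_q(G(1-\Phi_L))$ is bounded uniformly in $L$. By interpolation we can fix $L$ so that
\[
N_q(G(1-\Phi_L))\,N_q(M)\leq\tfrac12\qquad\mbox{for $q=2$ and $q=p$.}
\]
Iterating (\ref{iter}) gives the series
\[
X=\sum_{l\geq0}[G(1-\Phi_L)]^l\,G\,(\Phi_LX)\,M^{l+1},
\]
which converges in norm on $L^2$. By Theorem~\ref{thm:loc} it also converges for $N_p$. Thus $N_p(X)<\infty$ whenever $s(p)<s_0$.

Next, $X=GXM$ shows that the $X_j$ are uniformly bounded from $L^2$ to $H^1$. Since $X_j=P_{V_j}X_jP_0^{-1}\tilde\beta(|D|)$, they are also uniformly bounded from $L^2$ to $\dot H^{-1}$. Hence $N_2(\Delta_lX)\lesssim2^{-|l|}$. For $s(q)<s_0$, $N_q(\Delta_lX)$ is bounded uniformly in $l$. Interpolation gives $N_p(\Delta_lX)\lesssim2^{-c|l|}$ for some $c>0$. The Littlewood--Paley inequality now yields
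\begin{eqnarray*}
\Big\|\sum_{j\in{\cal J}}W\Delta_jf\Big\|_{L^p}
&\lesssim&\sum_l\Big\|\Big(\sum_{j\in{\cal J}}|\Delta_{j+l}W\Delta_jf|^2\Big)^{1/2}\Big\|_{L^p}\\
&\lesssim&\sum_l2^{-c|l|}\Big\|\Big(\sum_j|\tilde\beta(2^{-j}|D|)f|^2\Big)^{1/2}\Big\|_{L^p}\ \lesssim\ \|f\|_{L^p}.
\end{eqnarray*}
\cqfd

{\em Proof of Theorem~\ref{thm:short}}: Take ${\cal J}=\{j\geq j_0\}$, with $j_0$ such that $\sum_{j\in\cal J}\Delta_j\theta(P_0)=\theta(P_0)$. For $j\in{\cal J}$ we have $|V_j|\leq\kappa\min\{1,|x|^{-1-\sigma}\}$ with $\kappa$ fixed. By Poincar\'e's inequality these potentials satisfy (\ref{class}) for suitable $A$ and $\delta$.

Let $z=i-\kappa-1$. The kernel of $(P_0-z)^{-1}$ is dominated by that of $(P_0+\kappa+1)^{-1}$. By the Neumann series, each $(P_{V_j}-z)^{-1}$ is dominated by $(P_0+1)^{-1}$, and hence by the maximal function. So Proposition~\ref{prop:sum} applies with $s_0=\frac\sigma{n-1}$. \cqfd

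For Theorem~\ref{thm:main} we need two elliptic estimates.

\begin{lemma}\label{lem:pV}
If $V$ satisfies {\rm(\ref{hyp})}, then $p_V>\frac{2n}{n-2}$, and {\rm(\ref{HLS})} holds for $\frac{2n}{n-2}\leq p<p_V$.
\end{lemma}

{\em Proof}: We use Hardy's inequality $\||x|^{-\alpha}u\|_{L^2}\lesssim\|u\|_{\dot H^\alpha}$, $0\leq\alpha<n/2$, and its dual. They show that
\[
L_\zeta=|x|^{-1-\zeta}\,(1+P_0^{-1}V)\,|x|^{1+\zeta}
\]
is an analytic family of bounded operators on $L^2$ for $|{\rm Re}\,\zeta|<\frac12$. The operator $L_0$ has the inverse $1-|x|^{-1}P_V^{-1}V|x|$. So $L_\zeta$ is invertible for small $|\zeta|$.

For imaginary $\zeta$ we have $L_\zeta^{-1}=|x|^{-\zeta}L_0^{-1}|x|^\zeta$. By analytic continuation this holds for all small $\zeta$, as forms on $C_0^\infty(\RR^n\setminus0)$. Fix a small $\zeta>0$. For $F\in C_0^\infty$ and $u=P_V^{-1}F=(1+P_0^{-1}V)^{-1}P_0^{-1}F$ we deduce
\[
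\|Vu\|_{\dot H^{\zeta-1}}\lesssim\||x|^{-1-\zeta}u\|_{L^2}\lesssim\||x|^{-1-\zeta}P_0^{-1}F\|_{L^2}\lesssim\|F\|_{\dot H^{\zeta-1}} .
\]
Hence $\|u\|_{\dot H^{\zeta+1}}\lesssim\|F\|_{\dot H^{\zeta-1}}$. By Sobolev embedding, (\ref{HLS}) holds with $s(p)=(1+\zeta)/n$. It holds with $s(p)=1/n$ by (\ref{hyp}), and the last claim follows by interpolation. \cqfd

\begin{lemma}\label{lem:G}
If $V$ satisfies {\rm(\ref{hyp})} and $z=\pm i$, then $G=((P_{V_j}-z)^{-1})_{j\in\ZZ}$ satisfies $N_p(G)<\infty$ for $p_*'<p<p_*$.
\end{lemma}

{\em Proof}: By duality it suffices to treat $2<p<p_*$. Choose $q$ with $\max\{p,\frac{2n}{n-2}\}<q<p_*$, and let $\frac1b=\frac1q+\frac2n$. Since $s(q)<\frac1{n-1}<\frac2n$, we have $b<2$, and $H^2\subset L^{q_1}$ for some $q_1>q$. Let $K_j=G_j-(P_0-z)^{-1}$. We claim that, uniformly in $j$,
\begin{equation}\label{room}
\|K_jF\|_{L^2\cap L^q}\lesssim\|F\|_{L^2+L^q}.
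\end{equation}

The bounds (\ref{hyp}) and (\ref{HLS}) are scale invariant, so we may take $j=0$. Let $F\in L^2$ with $\|F\|_{L^r}\leq1$, where $r=2$ or $r=q$. Then $g=(P_0-z)^{-1}F$ is bounded in $W^{2,r}\subset H^2_{\rm loc}$. By the inequalities of Hardy and H\"older, $\chi Vg$ is bounded in $H^{-1}\cap L^b$, and $(1-\chi)Vg$ is bounded in $L^2$. By (\ref{res}), $v=K_0F=-G_0Vg$ is bounded in $H^1$. The equation $P_Vv=zv-Vg$ then bounds $(1-\chi)v$ in $H^2\subset L^q$. Finally,
\[
P_V(\chi v)=z\chi v-[\Delta,\chi]v-\chi Vg
\]
is compactly supported and bounded in $L^b$. So (\ref{HLS}) bounds $\chi v$ in $L^q$. This proves (\ref{room}).

Given sequences $f_j$ and $h_j$, put $f=\sup_j|f_j|$ and $h=\sup_j|h_j|$. By (\ref{room}),
\[
\sum_j|\la U_jK_jU_j^{-1}f_j,h_j\ra|\lesssim\sum_j2^{-jn}\|U_j^{-1}f\|_{L^2+L^q}\|U_j^{-1}h\|_{L^2+L^{q'}} .
\]
The $K$-functional description of $L^p$ as a real interpolation space between $L^2$ and $L^q$ reads
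\[
\sum_j2^{-jn}\|U_j^{-1}f\|_{L^2+L^q}^p\approx\|f\|_{L^p}^p .
\]
The same holds for $h$ with the exponents $p'$ and $q'$. H\"older's inequality in $j$ now gives $N_p(K)<\infty$. Since $(P_0-z)^{-1}$ is dominated by the maximal function, $N_p(G)<\infty$. \cqfd

{\em Proof of Theorem~\ref{thm:main}}: Lemma~\ref{lem:pV} gives $p_*>\frac{2n}{n-2}$. All the $V_j$ satisfy (\ref{class}) with $\sigma=\delta=1$. By Lemma~\ref{lem:G}, Proposition~\ref{prop:sum} applies with ${\cal J}=\ZZ$ and $s_0=\frac12-\frac1{p_*}$. This bounds $W_\pm$. The range is symmetric under $p\mapsto p'$, so the adjoints are bounded too.

For the converse we may assume $p>\frac{2n}{n-2}$. The exponent $b$ in (\ref{HLS}) then lies between $p'$ and $p$, so $W^*$ is bounded on $L^b$. Here $\Pi=1$, and therefore
\[
(P_V+\eps)^{-1}=W(P_0+\eps)^{-1}W^*
\]
is bounded from $L^b$ to $L^p$, uniformly in $\eps>0$. By coercivity, $(P_V+\eps)^{-1}F$ converges weakly to $P_V^{-1}F$ in $\dot H^1$ as $\eps\to0$. This gives (\ref{HLS}). \cqfd

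\subsection{The Schr\"odinger and wave equations}

\begin{corol}\label{cor}
Let $V$ satisfy {\rm(\ref{hyp})}, and let $p_*'<p,q<p_*$. There is a constant $C$ such that for every bounded Borel function $\phi$,
\begin{equation}\label{transfer}
C^{-1}\|\phi(-\Delta)\|_{L^q\to L^p}\leq\|\phi(P_V)\Pi\|_{L^q\to L^p}\leq C\|\phi(-\Delta)\|_{L^q\to L^p}.
\end{equation}
For $2\leq p<p_*$, and in particular for $p=\frac{2n}{n-2}$, we have with $s=s(p)$
\begin{eqnarray*}
\|e^{-itP_V}\Pi f\|_{L^p}&\lesssim&|t|^{-ns}\|f\|_{L^{p'}},\\
\|P_V^{-(n+1)s/2}e^{it\sqrt{P_V}}\,\Pi f\|_{L^p}&\lesssim&|t|^{-(n-1)s}\|f\|_{L^{p'}}.
\end{eqnarray*}
\end{corol}

{\em Proof}: We have $\phi(P_V)\Pi=W\phi(P_0)W^*$ and $\phi(P_0)=W^*\phi(P_V)\Pi W$. Now use Theorem~\ref{thm:main} and the classical estimates for $V=0$. \cqfd

\begin{remark}\rm
Since $W$ acts only on $x$, spacetime estimates transfer in the same way when their spatial exponents lie in (\ref{range}). This includes all Strichartz estimates for (\ref{eq:S}) on the range of $\Pi$, with the inhomogeneous double endpoint. The range also contains $\frac{2n}{n-1}$, the critical exponent of the Bochner--Riesz problem and of the local smoothing problem for the wave equation. At that exponent, with derivatives measured by powers of $P_V$, these problems for $P_V\Pi$ are therefore equivalent to the Euclidean ones.
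\end{remark}

\subsection{Optimality}

We end by showing that the restriction $s(p)<\frac\sigma{n-1}$ cannot be relaxed.

\begin{theorem}\label{thm:sharp}
{\rm(a)} Let $0<\sigma\leq1$ with $(n,\sigma)\neq(3,1)$, and let $\beta=1$ near $k=1$. There are real potentials, with $\sup\la x\ra^{1+\sigma}|V|$ arbitrarily small, for which $W_\pm\beta(|D|)$ is unbounded on $L^p$ whenever $s(p)\geq\frac\sigma{n-1}$.

{\rm(b)} Let $n\geq4$. For $V$ in a dense $G_\delta$ subset of the real continuous functions supported in $\overline{B_1}$, the operators $W_\pm$ are unbounded on $L^p$ whenever $s(p)>\frac1{n-1}$.
\end{theorem}

As in \cite{GV,EGG}, the potentials oscillate so as to refocus a wave. We test them on waves coming from infinity, by means of a transference argument of de Leeuw type \cite{dL}.

\begin{lemma}\label{lem:transf}
Let $V$ be as in Theorem~\ref{thm:short} and let $\beta=1$ near $k$. Suppose that $W\beta(|D|)$ has norm $N$ on $L^p$. Then for $r=p$ and $r=p'$,
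\begin{equation}\label{Smat}
k^{n-2}|\la T(k)\E_ka,\E_kb\ra|\leq C_{n,p}(1+N)\|a\|_{L^r(S^{n-1})}\|b\|_{L^{r'}(S^{n-1})},\qquad a,b\in L^\infty .
\end{equation}
\end{lemma}

{\em Proof}: We may take $a$ and $b$ smooth. Let $\phi\in C_0^\infty(0,\infty)$ be supported where $\beta=1$. Define $f$ and $g$ by
\[
\hat f(\kappa\omega)=\kappa^{-\frac{n-1}2}\phi(\kappa)a(\omega),\qquad
\hat g(\kappa\omega)=\kappa^{-\frac{n-1}2}\phi(\kappa)b(\omega),
\]
and put $f_t=e^{-it|D|}f$, $g_t=e^{-it|D|}g$. Let $t\to+\infty$. By stationary phase, $f_t=O(t^{-\infty})$ for $|x|\leq t/2$, while for $|x|\geq t/2$
\[
f_t(x)=c\,|x|^{-\frac{n-1}2}a(x/|x|)\,\check\phi(|x|-t)+O\big(t^{-\frac{n+1}2}\la|x|-t\ra^{-\infty}\big).
\]
Here $c$ depends only on $n$, and the same holds for $g_t$. Consequently
\begin{equation}\label{far}
\limsup_{t\to+\infty}\|f_t\|_{L^p}\|g_t\|_{L^{p'}}\leq C\|\check\phi\|_{L^p}\|\check\phi\|_{L^{p'}}\|a\|_{L^p}\|b\|_{L^{p'}} .
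\end{equation}

On the other hand, (\ref{stat}) and $I_+=2\pi iI_0+I_-$ give
\[
\la Wf_t,g_t\ra=\la f,g\ra-2\pi i\la I_0(\beta T)f,g\ra-\int e^{-it\kappa}\la T(\kappa)E(\kappa)f,R^+(\kappa)g_t\ra\,d\kappa^2 .
\]
By (iii), the function
\[
R^+(\kappa)g_t=i\int_0^\infty e^{i\tau\kappa}(|D|+\kappa)^{-1}g_{t+\tau}\,d\tau
\]
is bounded in $L^2({\rm supp}\,\phi;Y)$. It tends to zero locally uniformly in $(\kappa,x)$, by nonstationary phase. So the last integral in the formula for $\la Wf_t,g_t\ra$ tends to zero, and
\[
\lim_{t\to+\infty}\la Wf_t,g_t\ra=(2\pi)^{-n}\int|\phi(\kappa)|^2\Big(\la a,b\ra-2\pi ic_n\kappa^{n-2}\la T(\kappa)\E_\kappa a,\E_\kappa b\ra\Big)\,d\kappa .
\]
Take $\phi(\kappa)=h^{-1/2}\phi_0((\kappa-k)/h)$. The right side of (\ref{far}) is independent of $h$. Letting $h\to0$ proves (\ref{Smat}) for $r=p$. The case $r=p'$ follows, since $T(k)$ equals its transpose and $\overline{\E_ka}=\E_k(\bar a(-\,\cdot))$. \cqfd

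{\em Proof of Theorem~\ref{thm:sharp}}: We use the real radial function
\[
u_0(x)=\E_11(x)=c\,|x|^{-\frac{n-1}2}\Big(\cos\big(|x|-\tfrac{(n-1)\pi}4\big)+O(|x|^{-1})\Big).
\]
For $\rho\geq 1$ let $a_\rho$ be the characteristic function of the cap $|\omega-e_n|\leq(20\rho)^{-1}$. Then
\begin{equation}\label{plane}
\big|\E_1a_\rho(x)-\|a_\rho\|_{L^1}e^{ix_n}\big|\leq\tfrac1{10}\|a_\rho\|_{L^1}\qquad\mbox{for }|x|\leq2\rho .
\end{equation}

(a) By interpolation with $L^2$ and Lemma~\ref{lem:transf}, it suffices to contradict (\ref{Smat}) for $k=1$ and $\frac1r=\frac12-\frac\sigma{n-1}>0$. Let $\rho_j=\Lambda^j$, $j\geq1$, with $\Lambda$ large, and let $\Omega_j=B_{2\rho_j}\setminus B_{\rho_j}$. For small $\eta>0$ define
\[
V=\eta\,|x|^{-1-\sigma}\cos(x_n)\,{\rm sgn}(u_0)\sum_j\one_{\Omega_j},\qquad
b_j=\rho_j^{\frac{n-1}2+\sigma}a_{\rho_j}.
\]
The spherical means of $\cos^2x_n$ tend to $\frac12$ at infinity. So (\ref{plane}) gives
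\[
{\rm Re}\int_{\Omega_j}Vu_0\,\overline{\E_1b_j}\geq c_0\eta,
\]
with $c_0>0$ independent of $j$, $\Lambda$ and $\eta$. By (ii) and the trivial bound,
\[
\|\E_1b_j\|_{L^2(\Omega_i)}\lesssim\min\big\{\rho_i^{1/2}\rho_j^\sigma,\ \rho_i^{n/2}\rho_j^{\sigma-\frac{n-1}2}\big\}.
\]
Hence, with $\nu=\min\{\sigma,\frac{n-1}2-\sigma\}>0$, we have for every $v$
\[
\int_{\Omega_i}|Vv\,\E_1b_j|\lesssim\eta\,\Lambda^{-\nu|i-j|}\|v\|_* .
\]
Now $T(1)u_0=V(u_0+v)$ with $v=-R^+(1)T(1)u_0$, and $\|v\|_*\lesssim\eta$ by (i). For $\Lambda$ large and $\eta$ small it follows that
\[
{\rm Re}\,\la T(1)\E_11,\E_1b_j\ra\geq\eta\,(c_0-C\Lambda^{-\nu}-C\eta)\geq c_0\eta/2\qquad\mbox{for all }j.
\]
We have $\|b_j\|_{L^{r'}}\approx1$, and the heights of the $b_j$ grow geometrically. Hence $\|b_1+\dots+b_l\|_{L^{r'}}\lesssim l^{1/r'}$. The bound (\ref{Smat}) would thus give $l\lesssim l^{1/r'}$ for all $l$, which is false.

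(b) For integers $k\geq2$ consider the linear functionals
\[
\ell_k(V)=k^{n-1}\la V\E_k1,\E_ka_k\ra/\|a_k\|_{L^2}.
\]
By (\ref{plane}) and the asymptotics of $u_0$, their norms are bounded below. By the Banach--Steinhaus theorem, $\sup_k|\ell_k(V)|\log k=\infty$ for $V$ in a dense $G_\delta$ set. Fix such a $V$.

The bound $\|\one_{B_1}R^+(k)\one_{B_1}\|_{L^2\to L^2}\lesssim1/k$ of \cite{Ag} shows that $T(k)-V=O(1/k)$ on $L^2(B_1)$. By (ii) and scaling, $\|\E_ka\|_{L^2(B_1)}\lesssim k^{-\frac{n-1}2}\|a\|_{L^2}$. So for $r>2$, along a sequence $k\to\infty$,
\[
\frac{k^{n-2}|\la T(k)\E_k1,\E_ka_k\ra|}{\|a_k\|_{L^{r'}}}\geq\frac{|\ell_k(V)|-C/k}k\,\frac{\|a_k\|_{L^2}}{\|a_k\|_{L^{r'}}}\gtrsim\frac{k^{(n-1)s(r)-1}}{\log k}.
\]
If $W$ were bounded on $L^p$, then (\ref{Smat}) would hold uniformly in $k$ with $r=\max\{p,p'\}$. This is impossible when $s(p)>\frac1{n-1}$. \cqfd

\end{document}
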